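\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\mf}[1]{\mathfrak{#1}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\U}{\mathrm{U}}
\newcommand{\E}{\mathrm{E}}
\newcommand{\T}{\mathrm{T}}
\newcommand{\Spin}{\mathrm{Spin}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Td}{\mathrm{Td}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\begin{document}
\title[K\"ahler--Einstein metrics and Hamiltonian actions]{K\"ahler--Einstein
metrics and Hamiltonian actions on compact irreducible Hermitian symmetric spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

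\begin{abstract}
We prove that a compact K\"ahler--Einstein manifold of positive scalar
curvature which is homeomorphic to a compact irreducible Hermitian symmetric
space is, up to scale, holomorphically isometric to it. The proof rests on a
sharp bound for the dimension of a compact group acting symplectically on such
a manifold.
\end{abstract}
\maketitle

\section{Introduction}

This paper is concerned with the K\"ahler structures, and with the compact
transformation groups, that the manifold underlying a compact irreducible
Hermitian symmetric space can carry.

Let $M=G/K$ be such a space, where $G$ is the identity component of the
isometry group. The coisotropic and the polar actions on $M$ are known. The
quadrics were treated by Podest\`a and Thorbergsson \cite{PT}, the
Grassmannians by Biliotti and Gori \cite{BG}, and the spaces $\Sp(n)/\U(n)$,
$\SO(2n)/\U(n)$, $\E_6/\T^1\cdot\Spin(10)$ and $\E_7/\T^1\cdot\E_6$ by
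Biliotti \cite{Bi}. These classifications fix the symmetric K\"ahler structure
and descend through the subgroups of $G$. One may ask whether the same manifold
has other K\"ahler structures, and whether these can have more symmetries.

Both questions are old. By Hirzebruch and Kodaira \cite{HK}, Novikov \cite{No}
and Yau \cite{Ya}, a K\"ahler manifold homeomorphic to $\PP^N$ is biholomorphic
to $\PP^N$. Brieskorn \cite{Br} proved the analogous statement for the quadric
$Q^N$, $N\geq3$, provided that $c_1$ is not negative when $N$ is even. Both
results depend on the very large Fano index of these spaces (see \cite{KO}).
For a general $M$, Hwang and Mok \cite{HM} proved rigidity under K\"ahler
deformations; this gives no information on complex structures in other
deformation families. Our main result needs only a homeomorphism.

\begin{thm}\label{main}
Let $M$ be a compact irreducible Hermitian symmetric space and let $X$ be a
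Fano manifold homeomorphic to $M$. Then $\dim\Aut(X)\geq\dim\Aut(M)$. If the
identity component of $\Aut(X)$ is reductive, then $X$ is biholomorphic to $M$.

In particular, a compact K\"ahler--Einstein manifold of positive scalar
curvature which is homeomorphic to $M$ is, after rescaling, holomorphically
isometric to $M$. If $\dim_\C M$ is odd, the hypothesis on the sign of the
scalar curvature can be dropped.
\end{thm}

Thus the lists in \cite{PT,BG,Bi} describe the coisotropic and the polar
actions for \emph{every} positive K\"ahler--Einstein metric on these manifolds,
whatever the complex structure and the smooth structure. We do not settle the
case of a Fano manifold with non-reductive automorphism group, nor the case
$c_1<0$ in even dimension.

The second question is an instance of W.-Y. Hsiang's problem of whether the
natural metric on a homogeneous space is the most symmetric one \cite{Hs}.
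Hauschild \cite{Ha} solved it for full flag manifolds. Theorem \ref{main} will
be deduced from the following answer for symplectic actions, including its
equality case.

\begin{thm}\label{sym}
Let $(X,\omega)$ be a compact symplectic manifold homeomorphic to $M=G/K$, and
let $L$ be a compact connected Lie group acting almost effectively on $X$ and
preserving $\omega$. Then $\dim L\leq\dim G$. If equality holds, then $L$ is
locally isomorphic to $G$, it acts transitively, and $X$ is equivariantly
symplectomorphic to $M$ with an invariant symplectic form.
\end{thm}

The method is as follows. The Euler characteristic of the bundle
$T_X\oplus\Omega^1_X$ depends only on $c_1$ and on the Pontryagin classes. This
forces a Fano manifold homeomorphic to $M$ to have at least as many holomorphic
vector fields as $M$. The determination of $c_1$ follows \cite{HK}, and
producing symmetries by an index computation is familiar from Salamon's work on
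quaternionic K\"ahler manifolds \cite{Sa}. A group of so large a dimension must
have a big principal isotropy group. The new ingredient is Proposition
\ref{orbit}: a Hamiltonian manifold with $b_2=1$ and non-abelian principal
isotropy has, in low degrees, the homotopy groups of a single orbit. Comparing
these with the homotopy groups of $M$ excludes all non-transitive actions of
large groups.

Section 2 collects the numerical data and a dimension count for flag manifolds.
Section 3 contains the study of the symplectic cross-section. In Sections 4 to 7
we bound the simple groups acting non-transitively, one family of spaces at a
time. Theorems \ref{sym} and \ref{main} are proved in Sections 8 and 9. The
Appendix tabulates the exceptional flag manifolds with $b_2=1$.

\section{Preliminaries}

We put $N=\dim_\C M$ and $\rho=\dim G/N$, and we denote by $\iota$ the Fano
index of $M$. The Coxeter number of a simple group $L$, that is, the largest
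degree of a basic invariant, is denoted by $h(L)$. We abbreviate
$\pi_i(\,\cdot\,)\otimes\Q$ to $\pi_i^\Q$. For compact connected groups
$H\subset L$ and $j\geq1$ we have
\begin{equation}\label{ker}
\pi_{2j}^\Q(L/H)=\ker\big(\pi_{2j-1}^\Q(H)\to\pi_{2j-1}^\Q(L)\big),
\end{equation}
and $\dim\pi^\Q_{2j-1}(H)$ is the number of basic invariants of $H$ of degree
$j$. This gives the last column of Table \ref{t1}, which lists each space once.
It also shows that $\pi_4^\Q(M)=0$ in the last four rows.

\begin{table}[ht]
\caption{}\label{t1}
\small
\[
\begin{array}{|l|c|c|c|c|}\hline
M & N & \iota & \dim G & \pi^\Q_{2j}(M)\neq0\text{ for}\\ \hline\hline
\PP^N & N & N+1 & N(N+2) & \\ \hline
Q^N,\ N\geq3 & N & N & (N+1)(N+2)/2 & \\ \hline
\Gr_k(\C^n),\ 2\leq k\leq\frac n2,\ n\geq5 & k(n-k) & n & n^2-1 & j\leq k\\ \hline
\Sp(n)/\U(n),\ n\geq3 & n(n+1)/2 & n+1 & n(2n+1) & j=3\\ \hline
\SO(2n)/\U(n),\ n\geq5 & n(n-1)/2 & 2n-2 & n(2n-1) & j=3\\ \hline
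\E_6/\T^1\cdot\Spin(10) & 16 & 12 & 78 & j=4\\ \hline
\E_7/\T^1\cdot\E_6 & 27 & 18 & 133 & j=5\\ \hline
\end{array}
\]
\end{table}

In this section $(X,\omega)$ is a compact symplectic manifold homeomorphic to
$M$. Since $X$ is simply connected, every symplectic action of a compact
connected group on $X$ is Hamiltonian. Let $\eta$ be the generator of
$H^2(X;\Z)$ which is a positive multiple of $[\omega]$, and write
$c_1(X)=\iota_X\eta$. After composing with an antiholomorphic involution of $M$
if necessary, the homeomorphism matches $\eta$ with the ample generator of
$H^2(M;\Z)$. It then preserves the orientations. It also preserves the rational
Pontryagin classes \cite{No}. Hence the polynomial
\[
P(t)=\int_X e^{t\eta}\hat A(X)
\]
is the same for $X$ and for $M$. For $j\in\Z$ we have
$P(\frac\iota2+j)=\chi(M,\mathcal O(j))$. By Kodaira vanishing,
\begin{equation}\label{P}
P(\tfrac\iota2+j)=0\ \ (-\iota<j<0),\qquad P(\tfrac\iota2)=1,\qquad
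P(\tfrac\iota2+j)>1\ \ (j>0).
\end{equation}

\begin{lem}\label{index}
We have $\iota_X\equiv\iota\pmod 2$, and the Todd genus of $X$ is
$\Td(X)=P(\iota_X/2)$. If $\iota_X>0$ and $\Td(X)=1$, then $\iota_X=\iota$.
\end{lem}
\begin{proof}
The class $w_2$ is a homotopy invariant, and the Todd class is
$e^{c_1/2}\hat A$. Now apply (\ref{P}) with $j=(\iota_X-\iota)/2>-\iota$.
\end{proof}

The second part of the next lemma is in the spirit of \cite{Ha}.

\begin{lem}\label{deg}
\begin{enumerate}
\item If a compact connected group has a representation on $\C^a$ with finite
kernel, then its basic invariants have degree at most $a$.
\item If a compact simple group $L$ acts symplectically and non-trivially on
$X$, then $h(L)\leq h(G)$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $\mf t$ be a Cartan subalgebra of the group and $W$ the Weyl group. Let
$R_e\subset\R[\mf t]^W$ be the subalgebra generated by the basic invariants of
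degree at most $e$. If a family of linear forms spanning $\mf t^*$ is integral
over $R_e$, then $R_e$ has transcendence degree $\dim\mf t$, so all basic
invariants have degree at most $e$. This proves (1), because the weights are
the roots of the characteristic polynomial.

For (2), put $e=h(G)$. By Borel \cite{Bo}, $H^*(X;\R)=\R[x]/(r_1,\dots,r_l)$,
where $x=(x_1,\dots,x_l)$ and the $r_i$ have cohomological degree at most $2e$.
Since $X$ has no odd cohomology, $H_L^*(X)$ is a free module over
$H^*(BL)=\R[\mf t]^W$, and it is generated as an algebra over $H^*(BL)$ by
homogeneous lifts $\tilde x$ of $x$. Each $r_i(\tilde x)$ is a polynomial in
$\tilde x$ with coefficients in $H^{>0}(BL)$. For degree reasons these
coefficients lie in $R_e$. By the graded Nakayama lemma, $R_e[\tilde x]$ is a
finite $R_e$-module. It contains $H^2_L(X)$, and in particular the equivariant
symplectic class.

Restrict this class to a fixed point of the maximal torus at which the moment
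map is not zero. We obtain a non-zero $\lambda\in\mf t^*$ which is integral over
$R_e$. The same then holds for the $W$-conjugates of $\lambda$, and these span
$\mf t^*$.
\end{proof}

Let $L$ be compact and simple, let $C\neq L$ be the centralizer of a torus, and
put $2f=\dim L/C$. We call $C$ \emph{maximal} if $b_2(L/C)=1$; in this case
$\iota'$ denotes the Fano index of $L/C$. Define $\theta(f)>0$ by
$\theta(\theta+1)/2=f$. We say that $(L,C)$ is \emph{small} if
$\dim L\leq4f-\theta(f)$, and \emph{large} otherwise. Both $4f-\theta(f)$ and
$4-\theta(f)/f=4-2/(\theta(f)+1)$ increase with $f$, and
$\dim G\geq4N-\theta(N)$ in every row of Table \ref{t1}. Therefore
\begin{equation}\label{small}
(L,C)\text{ small and }f\leq N\quad\Longrightarrow\quad\dim L\leq\rho f .
\end{equation}

\begin{lem}\label{large}
Up to coverings and automorphisms, a large pair is of one of the following types.
\begin{enumerate}
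\item[(I)] $L=\SU(m)$ and $L/C=\Gr_a(\C^m)$, $a\leq m/2$.
\item[(II)] $L=\SU(m)$ and $C$ has at least three diagonal blocks, one of them
of size $b>m/2$.
\item[(III)] $C=C'\times C_0$ with $C'\subset\U(a)$. Here, with $v=m-2a$, either
$L=\SO(m)$, $m\geq7$, $C_0=\SO(v)$ and $v\geq4a-1$, or $L=\Sp(m/2)$,
$C_0=\Sp(v/2)$ and $v\geq4a-2$.
\item[(IV)] $L/C=\SO(2m)/\U(m)$.
\item[(V)] $L$ is exceptional, $C$ is maximal, and $(\dim L,f,\iota')$ is one of
$(78,16,12)$, $(133,27,18)$, $(133,33,17)$, $(248,57,29)$.
\end{enumerate}
\end{lem}
\begin{proof}
Put $\delta=4f-\dim L$, so that small means $\delta\geq\theta(f)$. For fixed
$L$, smallness is preserved when $f$ increases.

Let $L=\SU(m)$ and let $b_i$ be the sizes of the blocks. Then
$\delta=1+\sum b_i(m-2b_i)$ and $\theta(f)\leq m-1$. Suppose that there are at
least three blocks, all of size at most $m/2$. The smallest size $c$ satisfies
$m-2c\geq c$, so $(c-1)(m-2c-2)\geq0$. This says $c(m-2c)\geq m-2$, and hence
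$\delta\geq m-1$.

Let $L=\SO(m)$ and $C=\U(a)\times\SO(v)$ with $v\geq1$. Then $f=av+a(a-1)/2$, so
$\theta(f)\leq a+v-1$. Moreover
\[
\delta-(a+v-1)=(v-1)(2a-1-v/2).
\]
So the pair is small if $v\leq4a-2$, and it stays small when $\U(a)$ is replaced
by some $C'\subset\U(a)$. If $v=0$ and $C\subsetneq\U(m/2)$, then $f$ is at least
as large as for the small pair given by $a=m/2-1$, $v=2$.

Let $L=\Sp(m/2)$ and $C=\U(a)\times\Sp(u)$, $v=2u$. Then $f=2au+a(a+1)/2$,
$\theta(f)\leq a+2u$ and $\delta-(a+2u)=u(4a-2u-3)$. So the pair is small if
$u\leq2a-2$.

For exceptional $L$, Table \ref{t2} shows that the large pairs with $C$ maximal
are those in (V). A non-maximal $C$ which lies only in such subgroups has $f=24$
for $\E_6$ and $f=43$ for $\E_7$. These two pairs are small.
\end{proof}

\section{The cross-section}

In this section $(X,\omega)$ is any compact simply connected symplectic manifold
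of dimension $2N$ with $b_2(X)=1$. Let $L$ be a compact connected group acting
on $X$ with moment map $\mu:X\to\mf l^*\cong\mf l$, normalized by
$d\langle\mu,\xi\rangle=-\omega(\xi_X,\cdot)$. Fix a closed Weyl chamber
$\mf t_+$. We use the following two results from \cite[Section 3]{LMTW}; the
first goes back to Guillemin and Sternberg \cite{GS}.

\begin{itemize}
\item \emph{Cross-sections.} Let $\tau$ be an open face of $\mf t_+$ with
centralizer $D$, and let $U=D\cdot\{\lambda\in\mf t_+:L_\lambda\subset D\}$. Then
$Y=\mu^{-1}(U)$ is a $D$-invariant symplectic submanifold with moment map
$\mu|_Y$. The set $L\cdot Y$ is open and is isomorphic to $L\times_DY$.
\item \emph{The principal face.} There is a unique open face $\sigma$ with
$\mu(X)\cap\mf t_+\subset\overline\sigma$ such that $Y_\sigma=\mu^{-1}(\sigma)$ is
non-empty. Let $C$ be its centralizer. Then $Y_\sigma$ is a connected symplectic
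submanifold, $L\cdot Y_\sigma\cong L\times_CY_\sigma$ is open and dense, and
$[C,C]$ acts trivially on $Y_\sigma$.
\end{itemize}

If $2f=\dim L/C$, then $\dim Y_\sigma=2(N-f)$. The action is transitive exactly
when $f=N$.

Assume now that $L$ is simple and simply connected, that it acts non-trivially,
and that $C$ is not abelian. Choose a simple factor $C_0$ of $C$. Let $A$ be the
set of simple roots which are not roots of $C$ and are adjacent to the Dynkin
diagram of $C_0$. Let $\tau$ be the face on which exactly the simple roots
outside $A$ vanish. Take the corresponding $D$, $U$ and $Y$, and put
$\Omega=L\cdot Y$. The group $C_0$ is normal in $D$ and $D\cdot Y_\sigma$ is
dense in $Y$, so $C_0$ acts trivially on $Y$.

Let $d$ be the least dimension of a non-trivial irreducible real $C_0$-submodule
of $\mf l/\mf c$. Note that $d\geq3$.

\begin{lem}\label{codim}
The closed set $X\setminus\Omega$ is contained in a finite union of submanifolds
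of codimension at least $d+1$.
\end{lem}
\begin{proof}
Let $x\in X\setminus\Omega$. We show that the orbit type stratum through $x$ has
codimension at least $d+1$. After moving $x$ by $L$, we have $x=\lim y_n$ with
$y_n\in Y_\sigma$. Then $C_0$ fixes $x$, and $\lambda=\mu(x)\in\overline\sigma$
is annihilated by some $\alpha\in A$. Let $V=T_xX/T_x(Lx)$ be the slice
representation.

We claim that $C_0$ acts non-trivially on $V$. Let $\mf n$ be the kernel of the
action of $\mf l_x$ on $V$. The form $\omega$ defines an equivariant surjection
$V\to(\mf l_\lambda/\mf l_x)^*$. Hence the ideal $\mf n$ of $\mf l_x$ commutes
with the orthogonal complement of $\mf l_x$ in $\mf l_\lambda$, and so it is an
ideal of $\mf l_\lambda$. Suppose that $\mf n\supset\mf c_0$. Since $\alpha$ is
adjacent to the diagram of $C_0$, it is a root of $\mf n$. By the slice theorem
there are $g_n\to1$ in $L$ with
$\mathrm{Ad}(g_n)\mf n\subset\mf l_{y_n}\subset\mf c$. In the limit
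$\mf n\subset\mf c$. This is absurd, because $\alpha$ is not a root of $C$.

The normal space $\nu$ of the stratum at $x$ is the complement of $V^{L_x}$ in
$V$. So $C_0$ acts non-trivially on $\nu$. For large $n$ the points $x$ and $y_n$
lie in the same component of $X^{C_0}$. Therefore, as a $C_0$-module,
$T_xX\cong T_{y_n}X$ is the sum of $\mf l/\mf c$ and a trivial module. It follows
that $\nu$ contains a non-trivial irreducible submodule of dimension at least $d$.

Finally, $\nu^{C_0}\neq0$. Otherwise $X^{C_0}$ would lie in the stratum near
$x$. The stratum would then contain a non-empty open subset of $Y_\sigma$, and
hence an open subset of $X$. This contradicts $\nu\neq0$.
\end{proof}

\begin{prop}\label{orbit}
There is a point $y\in X$ whose isotropy group $H$ satisfies
$C_0\subset H\subset D$ and such that the map $\pi_i(L/H)\to\pi_i(X)$ is bijective
for $i<d$ and surjective for $i=d$.
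\end{prop}
\begin{proof}
By Lemma \ref{codim} and general position, the inclusion $\Omega\subset X$ has
the stated properties. It is thus enough to find a $D$-orbit in $Y$ whose
inclusion is a weak homotopy equivalence. Since $d\geq3$, the space $\Omega$ is
simply connected and $b_2(\Omega)=1$. Hence $Y$ is connected, and
\begin{equation}\label{H2}
H^2_D(Y;\R)=H^2_L(\Omega;\R)=H^2(\Omega;\R)\cong\R .
\end{equation}

\emph{Step 1: there are $\mu_0\in\tau$ and a $D$-invariant $1$-form $\vartheta$ on
$Y$ such that}
\begin{equation}\label{exact}
\omega=d\vartheta,\qquad
\langle\mu-\mu_0,\xi\rangle=\vartheta(\xi_Y)\quad(\xi\in\mf d).
\end{equation}
Let $\mf u\subset\mf l^\C$ be the sum of the positive root spaces which are not
in $\mf d^\C$. For $\lambda\in\mf d$ let $E(\lambda)$ be the Hermitian operator
$-i\,\mathrm{ad}\,\lambda$ on $\mf u$. Then $U=\{\lambda\in\mf d:E(\lambda)>0\}$,
so $U$ is convex. The function $F=-\log\det E$ on $U$ is $D$-invariant. On
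bounded sets it tends to $+\infty$ at the boundary of $U$. Since $X$ is compact,
$F\circ\mu$ attains a minimum at some $y_0\in Y$.

Put $\lambda_0=\mu(y_0)$ and $\xi_0=\nabla F(\lambda_0)\in\mf d$. The function
$\langle\mu,\xi_0\rangle$ on $Y$ is critical at $y_0$, so $\xi_0\in\mf d_{y_0}$.
Moreover
\begin{equation}\label{neg}
\langle\zeta,\xi_0\rangle=-\mathrm{tr}\big(E(\lambda_0)^{-1}E(\zeta)\big)<0
\qquad\text{for all }\zeta\in U .
\end{equation}

Fix $\zeta\in\tau$. It is central in $\mf d$, so it is a closed equivariant
$2$-form on $Y$ in the Cartan model. The moment part of an exact equivariant
$2$-form vanishes at each point on the isotropy algebra of that point. So by
(\ref{neg}) the class of $\zeta$ is not zero. By (\ref{H2}) the equivariant
symplectic class is $c[\zeta]$ for some $c\in\R$. Evaluation at $(y_0,\xi_0)$
gives $\langle\lambda_0,\xi_0\rangle=c\langle\zeta,\xi_0\rangle$, and $c>0$ by
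(\ref{neg}). Then $\mu_0=c\zeta$ satisfies (\ref{exact}) for a suitable
$\vartheta$.

\emph{Step 2: $Z=\mu^{-1}(\mu_0)$ is a non-empty finite union of $D$-orbits.}
Define a $D$-invariant vector field $\Lambda$ on $Y$ by
$\omega(\Lambda,\cdot)=\vartheta$, and let $\varphi_t$ be its flow. By
(\ref{exact}),
\[
\varphi_t^*\omega=e^t\omega,\qquad \mu\circ\varphi_t-\mu_0=e^t(\mu-\mu_0).
\]
The set $U$ is convex and contains $\mu_0$, and $\mu:Y\to U$ is proper. Hence
$\varphi_t$ is defined on all of $Y$ for $t\leq0$. As $t\to-\infty$ it moves each
compact set into any given neighbourhood of $Z$. In particular $Z\neq\emptyset$.

On the compact set $Z$ the flow is defined for all $t$. By Sjamaar and Lerman
\cite{SL}, the compact reduced space $Z/D$ is a finite union of connected
symplectic manifolds, the components of the orbit type strata, and each of them
has finite symplectic volume \cite[Section 3]{SL}. The flow maps each of these
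manifolds onto itself and multiplies its symplectic form by $e^t$. So each of
them is a point.

\emph{Step 3.} By Step 2, $Z$ is a compact submanifold of $Y$. It is invariant
under the flow, and the flow moves every compact set into a tubular
neighbourhood of $Z$. Hence $Z\subset Y$ is a weak homotopy equivalence. Since
$Y$ is connected, $Z$ is a single orbit $D/H$. We have $H\supset C_0$, because
$C_0$ acts trivially on $Y$.
\end{proof}

For the rest of this section $X$ is homeomorphic to $M$.

\begin{prop}\label{max}
Suppose that $C$ is maximal and non-abelian, and that $L$ is not transitive.
Then $H=C$ in Proposition \ref{orbit}, and
\[
\iota\geq\iota'+N-f .
\]
\end{prop}
\begin{proof}
Here $D=C$, $Y=Y_\sigma$ and $\sigma=\R_{>0}\varpi$ for a fundamental weight
$\varpi$. We have $H\supset[C,C]$ and $\pi_2^\Q(L/H)\neq0$. By (\ref{ker}) this
forces $H=C$, so $Z=\{y\}$.

Write $\mu|_Y=s\varpi$ and $\mu_0=s_0\varpi$. The set $Y\setminus\{y\}$ is
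connected, since $\dim Y\geq2$. So $s-s_0$ has constant sign on it. If this sign
were positive, $Y$ would be compact, which is impossible because $\omega|_Y$ is
exact. Thus $\mu(X)\cap\mf t_+$ is contained in the segment $[0,\mu_0]$.

Let $\xi$ be in the interior of $\mf t_+$. Then $y$ is the only maximum point of
$\langle\mu,\xi\rangle$ on $X$. By the localization formula for the Todd genus
(see \cite{Fe}), the Todd genus of a Hamiltonian circle manifold is that of the
fixed component on which the Hamiltonian is maximal. Taking $\xi$ rational, we
get $\Td(X)=1$.

Moreover, all isotropy weights at $y$ take non-zero values of the same sign on
$\xi$. The $N-f$ weights of $T_yY$ are integer multiples of $\varpi$. The weights
of the tangent space of the orbit $O=L/C$ add up to $\pm\iota'\varpi$. Hence the
normal bundle of $O$ is a sum of $N-f$ positive powers of the ample generator of
$O$. By Proposition \ref{orbit}, restriction $H^2(X;\Z)\to H^2(O;\Z)$ is an
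isomorphism. Therefore $\iota_X\geq\iota'+N-f>0$. By Lemma \ref{index},
$\iota_X=\iota$.
\end{proof}

Our next goal is the following statement.

\begin{prop}\label{key}
If a simple group $L$ acts symplectically, non-trivially and non-transitively on
$X$, then $\dim L\leq\rho f$.
\end{prop}

From here to the end of Section 7 we argue by contradiction and assume that
\begin{equation}\label{hyp}
\dim L>\rho f,\qquad f<N .
\end{equation}
By (\ref{small}) the pair $(L,C)$ is large, so it appears in Lemma \ref{large}.
It is not $(\SU(2),\T^1)$, which is small, and so $C$ is not abelian. We record
two consequences of (\ref{hyp}) that will be used repeatedly.

\begin{lem}\label{A}
Suppose that $C$ is maximal and that $M$ is neither a projective space nor a
quadric. Then $\iota^2>\dim G+1$. If moreover $\pi_4^\Q(M)=0$, then $(L,C)$ is of
type {\rm(IV)} with $m\geq5$, or of type {\rm(V)}.
\end{lem}
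\begin{proof}
By Proposition \ref{max}, $f-\iota'\geq N-\iota\geq1$. So $L/C$ is neither a
projective space nor a quadric. This leaves type (I) with $a\geq2$ and $m\geq5$,
type (III) with $a\geq2$, type (IV) with $m\geq5$, and type (V).

In all these cases $\iota'^2\geq\dim L+1$. For (I) this is an equality. For (IV)
we have $\iota'=2m-2$, and (V) is checked directly. For (III) with $L$
orthogonal, $\iota'=a+v-1$ and
\[
\iota'^2-\dim L-1=v(v-3)/2-a(a+1)\geq0.
\]
For (III) with $L$ symplectic and $v=2u$, we have $\iota'=a+v+1$ and
\[
\iota'^2-\dim L-1=2u^2+3u-a^2+a\geq0.
\]
It follows that $\rho<\dim L/f<\iota'^2/f<\iota'$. With $w=N-f$ we obtain
\[
\iota^2\geq(\iota'+w)^2>\dim L+1+\iota'w>\rho f+1+\rho w=\dim G+1 .
\]

In types (I) and (III) the group $C$ has two simple factors, so
$\pi_4^\Q(L/C)\neq0$. Take as $C_0$ the factor $\SU(m-a)$, $\SO(v)$ or $\Sp(v/2)$.
Then $d\geq6$, and Propositions \ref{orbit} and \ref{max} give
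$\pi_4^\Q(M)\neq0$.
\end{proof}

Suppose now that $C$ is not maximal. Then $(L,C)$ is of type (II), or of type
(III) with $a\geq2$.

In type (II) we have $b\geq3$, and we take $C_0=\SU(b)$. Then
$D=\mathrm S(\U(a_1)\times\U(b)\times\U(a_2))$, where one of $a_1,a_2$ may be
zero. We put $a=\max(a_1,a_2)$, so that $a\leq m-b<b$.

In type (III) we take $C_0$ as in Lemma \ref{large}. Then $D=\U(a)\times C_0$.

The number $d$ equals $2b$ in type (II), $v$ in type (III) with $L$ orthogonal,
and $2v$ in type (III) with $L$ symplectic. In these three cases we call an
integer $j\geq2$ \emph{admissible} if, respectively,
\[
j\leq b,\qquad 2j<v,\qquad j\leq v .
\]
The integers $3$ and $a+1$ are always admissible.

\begin{lem}\label{B}
Suppose that $C$ is not maximal. If $j$ is admissible and $\pi_{2j}^\Q(M)\neq0$,
then $j\leq a$ and $\pi_4^\Q(M)\neq0$.
\end{lem}
\begin{proof}
Since $2j\leq d$, Proposition \ref{orbit} gives $\pi_{2j}^\Q(L/H)\neq0$. Locally
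$H=C_0\times H'$, and each simple factor of $H'$ has a non-trivial representation
on $\C^a$. For admissible $j$ the map $\pi_{2j-1}(C_0)\to\pi_{2j-1}(L)$ is an
isomorphism, because we are in the stable range. By (\ref{ker}), some simple
factor of $H'$ has a basic invariant of degree $j$. Lemma \ref{deg}(1) gives
$j\leq a$.

In particular $H$ has at least two simple factors, so $\pi_4^\Q(L/H)\neq0$. Since
$d\geq6$, this group is isomorphic to $\pi_4^\Q(M)$.
\end{proof}

\section{$M=\PP^N$ and $M=Q^N$}

\subsection{The case $M=\PP^N$}
The isotropy representation of $C$ on $\mf l/\mf c$ is unitary and has finite
kernel. Hence $\dim L\leq f(f+2)<\rho f$, which contradicts (\ref{hyp}).

\subsection{The case $M=Q^N$}
If $L=\SU(f+1)$ and $L/C=\PP^f$, Proposition \ref{max} gives $\iota\geq N+1$,
which is false.

For every other large pair, $\dim L\leq(f+1)(f+2)/2$. Indeed, $f\geq2m-4$ and
$m\geq4$ for $\SU(m)$, while $f\geq m-2$ for $\SO(m)$ and $f\geq m-1$ for
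$\Sp(m/2)$; type (V) is checked directly. The function $(f+1)(f+2)/(2f)$
increases for $f\geq2$ and equals $\rho$ at $f=N$. This contradicts (\ref{hyp}).

\section{$M=\Gr_k(\C^n)$}

Here $\iota^2=\dim G+1$, so $C$ is not maximal by Lemma \ref{A}. If $k>a$, then
Lemma \ref{B} with $j=a+1$ gives a contradiction. Hence $k\leq a$. Moreover
$h(L)\leq n$ by Lemma \ref{deg}(2).

\subsection{The case $L=\SU(m)$}
We have $m=h(L)\leq n$ and $k\leq a<m/2$. The manifold $L/C$ fibres over
$\Gr_a(\C^m)$, so $f\geq a(m-a)\geq k(m-k)$. The function
\[
\frac{m^2-1}{m-k}=m+k+\frac{k^2-1}{m-k}
\]
increases for $m\geq2k$. Therefore
\[
\frac{\dim L}{f}\leq\frac{m^2-1}{k(m-k)}\leq\frac{n^2-1}{k(n-k)}=\rho ,
\]
which contradicts (\ref{hyp}).

\subsection{The cases $L=\SO(m)$ and $L=\Sp(m/2)$}
We have $m\leq h(L)+2\leq n+2$ and $m\geq3a$. Put $\epsilon=-1$ in the orthogonal
case and $\epsilon=1$ in the symplectic case. Then $\dim L=m(m+\epsilon)/2$ and
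\[
f\geq a(2m-3a+\epsilon)/2\geq a(m+\epsilon)/2 .
\]
Hence $\dim L/f\leq m/a\leq(n+2)/k$. This is less than $\rho$, because
$(n+2)(n-k)\leq n^2-4$. Again (\ref{hyp}) is contradicted.

\section{$M=\Sp(n)/\U(n)$ and $M=\SO(2n)/\U(n)$}

For these spaces $\pi_4^\Q(M)=0$ and $\pi_6^\Q(M)\neq0$. Since $3$ is admissible,
Lemma \ref{B} shows that $C$ is maximal.

\subsection{The case $M=\Sp(n)/\U(n)$}
Here $\iota^2=(n+1)^2\leq\dim G+1$, which contradicts Lemma \ref{A}.

\subsection{The case $M=\SO(2n)/\U(n)$}
By Lemma \ref{A}, $(L,C)$ is of type (IV) with $m\geq5$, or of type (V).
Proposition \ref{max} gives
\[
(n-1)(n-4)/2=N-\iota\leq f-\iota'.
\]
In type (IV) this means $n\leq m$, contrary to $f<N$. In type (V) the pair
$(f,f-\iota')$ is $(16,4)$, $(27,9)$, $(33,16)$ or $(57,28)$. The inequality $N>f$
then forces $N-\iota$ to be at least $9$, $14$, $20$ or $44$ respectively. This is
again a contradiction.

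\section{$M=\E_6/\T^1\cdot\Spin(10)$ and $M=\E_7/\T^1\cdot\E_6$}

For these spaces $\rho\geq39/8$, $f<27$ and $\pi_4^\Q(M)=0$.

\subsection{The case of a maximal $C$}
By Lemma \ref{A} there are two possibilities. Either the pair is of type (IV)
with $m\geq5$, and $\dim L/f\leq9/2$; or $(\dim L,f)=(78,16)$, and
$\dim L/f=39/8$. Both contradict (\ref{hyp}).

\subsection{The case of a non-maximal $C$}
One of $\pi_8^\Q(M)$ and $\pi_{10}^\Q(M)$ is non-zero. So by Lemma \ref{B} the
integer $5$ is not admissible.

In type (II) this gives $b\leq4$, so $5\leq m\leq7$. Since $f\geq2m-3$, we get
$\dim L/f\leq48/11$.

In type (III) it gives $L=\SO(m)$ and $v\leq10$. Hence $a=2$, $11\leq m\leq14$ and
$f=2m-6$, so that $\dim L/f\leq91/22$.

Both bounds are less than $39/8$. This completes the proof of Proposition
\ref{key}.

\section{Hamiltonian actions}

We now prove Theorem \ref{sym}. After passing to a finite cover,
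$L=\T^z\times L_1\times\dots\times L_s$ with $L_i$ simple and simply connected.
The principal face of $L$ is the product of those of its factors. Let $2f_i$ be
the dimension of the flag manifold attached to $L_i$ in Section 3. Then
\[
N=f_1+\dots+f_s+r,\qquad 2r=\dim Y_\sigma .
\]
The central torus $\T^z$ acts almost effectively on $Y_\sigma$, because
$L\cdot Y_\sigma$ is dense. Its orbits are isotropic, so $z\leq r$.

\subsection{The non-transitive case}
Here $r\geq1$ and no $L_i$ is transitive. By Proposition \ref{key},
\[
\dim L\leq\rho(N-r)+r=\dim G-(\rho-1)r<\dim G .
\]

\subsection{The transitive case}
Here $r=0$, and $X=L/C$ is a coadjoint orbit. Since $b_2(X)=1$, the group $L$ is
simple and $C$ is maximal. The form $\omega$ is K\"ahler for an invariant complex
structure, which is Fano. By Lemma \ref{index}, $(f,\iota')=(N,\iota)$.

We may assume that $\dim L\geq\dim G$. It is then enough to show that $L/C$ is
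biholomorphic to $M$. Indeed, the image of $L$ is in that case conjugate in
$\Aut(M)$ to a subgroup of $G$, and so it is conjugate to $G$ itself.

If $M$ is a projective space or a quadric, then $\iota$ is $N+1$ or $N$, and the
theorem of Kobayashi and Ochiai \cite{KO} applies.

Let $M=\Gr_k(\C^n)$. By Lemma \ref{deg}(2), $h(L)\leq n$. For every simple group,
$\dim L=(h(L)+1)\,\mathrm{rank}\,L$ and $\mathrm{rank}\,L\leq h(L)-1$, with equality
only in type $A$. So $\dim L\geq n^2-1$ forces $L=\SU(n)$. Then
$L/C=\Gr_a(\C^n)$ with $a(n-a)=k(n-k)$, and this is $M$.

In the remaining four cases $\pi_4^\Q(L/C)=0$, so $C$ has only one simple factor.
As $\iota'<f$, the manifold $L/C$ is $\Sp(m)/\U(m)$, or $\SO(2m)/\U(m)$, or a flag
manifold of an exceptional group. Tables \ref{t1} and \ref{t2} show that among
these only $M$ has dimension $N$ and index $\iota$. Theorem \ref{sym} is proved.

\section{K\"ahler--Einstein metrics}

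We now prove Theorem \ref{main}. Let $X$ be a Fano manifold homeomorphic to $M$.
Then $\iota_X>0$ and $\Td(X)=\chi(X,\mathcal O_X)=1$. By Lemma \ref{index},
$\iota_X=\iota$. The Riemann--Roch theorem gives
\[
\chi(X,T_X)+\chi(X,\Omega^1_X)
=\int_Xe^{\iota\eta/2}\,\hat A(X)\,\mathrm{ch}(TX\otimes_\R\C).
\]
The right-hand side involves only $\eta$ and the rational Pontryagin classes, so
it has the same value for $X$ and for $M$. By Bott's theorem \cite{Bott},
$\chi(M,T_M)=\dim G$ and $\chi(M,\Omega^1_M)=-1$.

The odd Betti numbers of $X$ vanish, so $h^{1,q}(X)=0$ for even $q$. Hence
$\chi(X,\Omega^1_X)\leq-h^{1,1}(X)=-1$, and therefore $\chi(X,T_X)\geq\dim G$. Since
$T_X=\Omega_X^{N-1}\otimes K_X^{-1}$, the Akizuki--Nakano vanishing theorem gives
$H^q(X,T_X)=0$ for $q\geq2$. Thus
\[
\dim_\C\Aut(X)=h^0(X,T_X)\geq\chi(X,T_X)\geq\dim G=\dim_\C\Aut(M).
\]

Suppose that the identity component of $\Aut(X)$ is reductive, and let $L$ be a
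maximal compact subgroup of it. Then $\dim L\geq\dim G$. The group $L$ preserves a
K\"ahler form, obtained by averaging. By Theorem \ref{sym}, $X$ is equivariantly
diffeomorphic to $G/K$. The complex structure of $X$ is $G$-invariant, and the
only invariant complex structures on $G/K$ are that of $M$ and its conjugate.
Hence $X$ is biholomorphic to $M$.

Next let $X$ carry a K\"ahler--Einstein metric of positive scalar curvature. Then
$X$ is Fano. By Matsushima's theorem \cite{Ma}, the identity component of
$\Aut(X)$ is the complexification of the identity component of the isometry
group. We take the latter as $L$. The metric is then $G$-invariant on $G/K$. Since
the isotropy representation is irreducible, it is a multiple of the symmetric
metric.

Finally let $N$ be odd, and let $X$ be any compact K\"ahler manifold homeomorphic
to $M$. Its odd Betti numbers vanish, so $\chi(X,\mathcal O_X)\geq1$. The polynomial
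$P$ is odd. If $\iota_X\leq0$, then Lemma \ref{index} and (\ref{P}) give
$\chi(X,\mathcal O_X)=-P(-\iota_X/2)\leq0$, a contradiction. So $X$ is Fano, and every
K\"ahler--Einstein metric on $X$ has positive scalar curvature. Theorem \ref{main}
is proved.

\medskip
The space $M$ is locally rigid \cite{Bott}, and a K\"ahler limit of copies of $M$ is
again $M$ \cite{HM}. Together with Theorem \ref{main}, these facts give the
following.

\begin{cor}
Consider a smooth projective family of Fano manifolds homeomorphic to $M$, over a
connected base. If one member admits a K\"ahler--Einstein metric, or has reductive
automorphism group, then every member is biholomorphic to $M$.
\end{cor}

\section{Appendix}

Table \ref{t2} lists the complex dimension $f$ and the Fano index $\iota'$ of the
flag manifolds $L/C$ with $L$ exceptional and $C$ maximal. They are given in the
order of Bourbaki's numbering of the simple roots.

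\begin{table}[ht]
\caption{}\label{t2}
\small
\[
\begin{array}{|c|c|l|}\hline
L & \dim L & (f,\iota')\\ \hline\hline
\mathrm G_2 & 14 & (5,5),\ (5,3)\\ \hline
\mathrm F_4 & 52 & (15,8),\ (20,5),\ (20,7),\ (15,11)\\ \hline
\E_6 & 78 & (16,12),\ (21,11),\ (25,9),\ (29,7),\ (25,9),\ (16,12)\\ \hline
\E_7 & 133 & (33,17),\ (42,14),\ (47,11),\ (53,8),\ (50,10),\ (42,13),\ (27,18)\\ \hline
\E_8 & 248 & (78,23),\ (92,17),\ (98,13),\ (106,9),\\
 & & (104,11),\ (97,14),\ (83,19),\ (57,29)\\ \hline
\end{array}
\]
\end{table}

\end{document}
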